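# A log log n threshold for embedding locally Euclidean metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$-point metric spaces in which every $k$ points embed isometrically in Hilbert space, and ask how small $k$ can be if the whole space is to embed with distortion $O(\sqrt{\log n})$. We prove that $k=C\log\log n$ suffices. A lower bound shows that $k=c\log\log n/\log\log\log n$ does not, so the threshold is $(\log\log n)^{1+o(1)}$. This determines the exponent of $\log n$ in the Hilbertian local-versus-global problem of Arora et al. and of Charikar, Makarychev and Makarychev throughout the range $C\log\log n\le k\le \exp((\log n)^{o(1)})$.

## 1. Introduction

Let $(X,d)$ be a metric space with $n$ points, and let $c_2(X)$ be the least distortion of an embedding of $X$ in Hilbert space. Call $X$ *$k$-Euclidean* if each subset with at most $k$ points embeds there isometrically. We wish to estimate
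$$D_k(n)=\sup\{c_2(X):\ |X|\le n,\ X\text{ is }k\text{-Euclidean}\}.$$
Every metric space is 3-Euclidean, so $D_3(n)$ is of order $\log n$ by [6, 16]. At the other end, $D_n(n)=1$.

The intermediate values matter in several settings.

1. *Distance geometry.* By Menger's theorem, subsets of size $N+3$ decide isometric embeddability in $\mathbb R^N$. No fixed size decides it for Hilbert space, and $D_k(n)$ measures what small subsets still imply.
2. *Convex relaxations.* Lift-and-project hierarchies produce distances that are embeddable on small sets, while rounding requires a global embedding.
3. *Sparse certificates.* By duality, $D_k(n)^2$ is the loss incurred when an inequality between graph Laplacians must be proved by squares of linear forms in $k$ variables.

The study of such questions began with Arora, Lovász, Newman, Rabani, Rabinovich and Vempala [3]. Charikar, Makarychev and Makarychev [9] essentially solved the version in which small subsets may be distorted by a constant larger than one. In the isometric version, their bounds for Hilbert space are
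$$c\sqrt{\frac{\log n}{\log k+\log\log n}}\ \le\ D_k(n)\ \le\ C\log\frac{2n}{k}.\tag{1.1}$$
For $k\le n^{1-\epsilon}$ the upper bound has the same order as Bourgain's, and we know of no published improvement. A different local hypothesis, that $X$ is a union of few Euclidean pieces, is treated in [7].

A natural approach is to run a reversible random walk and apply the hypothesis to independent branches leaving a common point, as O'Donnell and Schramm [19] do for pseudo-correlations. This shows that doubling the time multiplies the mean square displacement by at most $2+O(1/k)$. An embedding has to control about $\log n$ dyadic scales, however. The accumulated loss is then $n^{O(1/k)}$, which is unbounded unless $k$ is at least of order $\log n$.

Our starting point is that this loss can be cancelled exactly, by coupling the two branches with probability of order $1/k$. The coupling biases the vector-valued flow carried by the walk, and we remove the bias by inverting the conditional expectation operator of the coupling. The correction costs energy only to the extent that the steps of the flow are not Gaussian. In dimension $N$, the total deviation from Gaussianity over all scales is controlled by a von Neumann entropy, and so it is $O(\log N)$. Since we may take $N=O(\log n)$, the relevant quantity becomes $\log\log n$.

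Section 2 collects notation and standard facts. Section 3 states the upper bound and the estimates behind it. Section 4 gives the lower bound and locates the threshold. The proofs are in Section 5.

We do not determine $D_k(n)$ for constant $k\ge4$. We also leave open the factor $\sqrt{\log k+\log\log n}$ between our upper bound and the lower bound in (1.1).

## 2. Tools and definitions

The letters $C,c$ denote positive absolute constants that may change between lines. Balls $B(x,r)$ are closed, and pseudometrics are allowed. We write $\|\cdot\|_q$ for Schatten norms of matrices, $W_2$ for the quadratic Wasserstein distance between laws, and $\theta$ for a standard Gaussian vector in $\mathbb R^N$.

By Schoenberg's criterion [21], a finite space embeds isometrically in Hilbert space if and only if $\sum z_xz_yd(x,y)^2\le0$ whenever $\sum z_x=0$. By the Johnson–Lindenstrauss lemma [14], any $n$ points of Hilbert space can be mapped to $\mathbb R^N$, for $N\ge C\log n$, so that each distance is multiplied by a factor in $[1,2]$.

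For positive semidefinite matrices $A,B$, and for linear maps $S,T$ from $\mathbb R^N$ into a Hilbert space, we have the inequalities of Powers–Størmer [20] and Araki–Yamagami [1]:
$$\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1,\tag{2.1}$$
$$\|(S^*S)^{1/2}-(T^*T)^{1/2}\|_2^2\le2\|S-T\|_2^2.\tag{2.2}$$

Put
$$H(A)=-\operatorname{tr}A\log A,\qquad \operatorname{Ent}(A|B)=\operatorname{tr}(A\log A-A\log B-A+B).$$
We use Klein's principle: if $\sum_if_i(a)g_i(b)\ge0$ for all eigenvalues $a$ of $A$ and $b$ of $B$, then $\sum_i\operatorname{tr}f_i(A)g_i(B)\ge0$. Since $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, a random positive semidefinite matrix $U$ satisfies
$$H(\mathbb EU)-\mathbb EH(U)=\mathbb E\operatorname{Ent}(U|\mathbb EU)\ge\mathbb E\|U^{1/2}-(\mathbb EU)^{1/2}\|_2^2.\tag{2.3}$$
By Weyl's inequality, $N\times N$ positive semidefinite matrices of norm at most $N^2$ with $\|A-B\|_\infty\le1$ satisfy
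$$|H(A)-H(B)|\le CN^2\|A-B\|_\infty^{1/2}.\tag{2.4}$$

Let $\theta_1,\theta_2$ be jointly Gaussian standard vectors with cross-covariance $-I/2$. The operator $f\mapsto\mathbb E[f(\theta_2)|\theta_1]$ multiplies Hermite polynomials of degree $j$ by $(-1/2)^j$. It is a contraction from $L_2$ to $L_4$ [18], also on vector-valued functions.

**Definition 1.** A *network* on a finite space $V$ is a finite measure $\mu$ on triples $(x,y,\xi)\in V\times V\times\mathbb R^N$ that is invariant under $(x,y,\xi)\mapsto(y,x,-\xi)$ and satisfies $\int|\xi|^4d\mu<\infty$.

Write $\pi$ for the first marginal of $\mu$. Conditioning on $x$ defines a reversible walk whose steps carry labels $\xi$. We write $\mathbb E_x$ for expectation from $x$, and $\mathbb E_\pi=\sum_x\pi(x)\mathbb E_x$. Vertices with $\pi(x)=0$ are ignored. Put
$$b_x=\mathbb E_x\xi,\qquad\Sigma_x=\mathbb E_x\xi\xi^\top,\qquad\kappa_x=\min\mathbb E_x|\xi-\Gamma\theta|^2.$$
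The minimum is over matrices $\Gamma$ and couplings of $\xi$ with $\theta$. Rotating $\theta$, we may choose a minimizer $\Gamma_x\succeq0$. By least squares, $w=\xi-\Gamma_x\theta$ satisfies $\mathbb E_xw\theta^\top=0$. Together with (2.1), this gives
$$\Sigma_x=\Gamma_x^2+\mathbb E_xww^\top,\qquad\|\Sigma_x^{1/2}-\Gamma_x\|_2^2\le\kappa_x,\qquad|b_x|^2\le\kappa_x\le\operatorname{tr}\Sigma_x.\tag{2.5}$$

## 3. Upper bounds

Our main result is the following.

**Theorem 1.** *There is an absolute constant $C$ such that $D_k(n)\le C\sqrt{\log n}$ whenever $n\ge3$ and $k\ge C\log\log n$.*

The local hypothesis is used through one inequality.

**Lemma 1.** *Let $V$ be $(3m+1)$-Euclidean and $o\in V$. Let $(y_1,y_2,y_3)$ be an exchangeable random triple in $V$, and let $y_1'$ be an independent copy of $y_1$. Then*
$$\frac{m-1}{m}\cdot\frac{\mathbb E\,d(y_1,y_1')^2}{2}+\frac1m\cdot\frac{\mathbb E\,d(y_1,y_2)^2}{3}\le\mathbb E\,d(o,y_1)^2.$$

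We apply it to maps $F:V\to\mathbb R^N$ that are Lipschitz up to an additive error:
$$|F(x)-F(y)|\le d(x,y)+\delta\qquad(x,y\in V).\tag{3.1}$$

**Proposition 1.** *There is an absolute constant $C_0$ with the following property. Let $N\ge C_0$ and $m\ge C_0\log N$, and let $V$ be a finite $(3m+1)$-Euclidean space. Let $\mu$ be a network on $V$ of mass at most one, with $|\xi|\le1$ and $|b_x|\le\beta$, where $2^{-N/2}\le\beta\le N^{-40}$. Then every $F$ satisfying (3.1) obeys*
$$\int\langle\xi,F(y)-F(x)\rangle\,d\mu\le2\Big(\int d(x,y)^2\,d\mu\Big)^{1/2}+N^{41}\beta\delta.$$

1. The Cauchy–Schwarz inequality gives such a bound with error $\delta$. The proposition makes the error proportional to the drift $\beta$.
2. The drift may be exponentially small in $N$. The proof then passes through order $N$ scales, although $m$ is only logarithmic in $N$.
3. The labels $\xi$ are not assumed to be close to Gaussian.

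By duality, Proposition 1 allows us to remove the additive error in (3.1). Let $X$ be $2k$-Euclidean and $r,\eta>0$. Form $X_{r,\eta}$ by adding, for each pair with $0<d(x,y)\le2r$, points that divide the segment $xy$ into $\lceil d(x,y)/\eta\rceil$ equal parts. Represent the point at parameter $s$ by $\nu=(1-s)\delta_x+s\delta_y$, and set
$$d(\nu,\nu')^2=-\tfrac12\sum_{x,y}(\nu-\nu')(x)\,(\nu-\nu')(y)\,d(x,y)^2.$$
Linear interpolation in local embeddings of $X$ shows that $X_{r,\eta}$ is $k$-Euclidean.

**Proposition 2.** *Let $N,m$ be as in Proposition 1, with $6\log_2n\le N\le n^{3/40}$, and let $X$ be an $n$-point $(6m+2)$-Euclidean metric space. Given $r,\delta>0$, put $\Lambda=N^{41}\delta$ and $\eta=\Lambda/n^3$. If $F:X_{r,\eta}\to\mathbb R^N$ satisfies (3.1), then there is $u:X\to\mathbb R^N$ such that $|u-F|\le3\Lambda$ on $X$ and*
$$|u(x)-u(y)|\le3d(x,y)\quad\text{whenever }d(x,y)\le2r.$$

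The maps to be smoothed come from the next statement.

**Proposition 3.** *Let $V$ be a finite $(3m+1)$-Euclidean space, $m\ge2$, coloured with $q\ge2$ colours. Let $r>0$, and let $T\le2^m$ be a power of two. There is a map $\Psi$ from $V$ to the unit ball of Hilbert space such that*
$$|\Psi(x)-\Psi(y)|^2\le C\log q\,\Big(\frac{d(x,y)^2}{r^2}+\frac1T\Big)\qquad(x,y\in V),$$
*and $|\Psi(x)-\Psi(y)|\ge1/2$ whenever $B(x,r)$ and $B(y,r)$ share no colour.*

Theorem 1 has the following algebraic form.

**Corollary 1.** *Let $L_A,L_B$ be Laplacians of nonnegatively weighted graphs on $n\ge3$ vertices, with $L_B\preceq L_A$. Then $(C\log n)L_A-L_B$ is a sum of matrices $zz^\top$ in which each $z$ has at most $C\log\log n$ nonzero entries.*

Indeed, the matrices $zz^\top$ with $z$ $k$-sparse and $\sum z_x=0$ generate a closed cone. By Schoenberg's criterion, its dual within the symmetric matrices with zero row sums consists of the squared $k$-Euclidean pseudometrics. For these, Theorem 1 gives $\sum B_{xy}d(x,y)^2\le C\log n\sum A_{xy}d(x,y)^2$.

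## 4. Lower bounds

We now show that the hypothesis on $k$ in Theorem 1 is nearly necessary.

**Theorem 2.** *There is an absolute constant $c>0$ such that, for all sufficiently large $n$ and all $k\ge3$,*
$$D_k(n)\ge\frac ck\,(\log n)^{\frac12+\frac1{8k}}.$$

If $k\le\log\log n/(16\log\log\log n)$, this gives $D_k(n)\ge c\sqrt{\log n}\,\log\log n$. The two theorems therefore locate the threshold.

**Corollary 2.** *Fix a sufficiently large constant $A$. For all large $n$, the least $k\ge3$ with $D_k(n)\le A\sqrt{\log n}$ satisfies*
$$\frac{\log\log n}{16\log\log\log n}\le k\le C\log\log n.$$

Theorem 1 and (1.1) also give $D_k(n)=(\log n)^{1/2+o(1)}$ whenever $C\log\log n\le k\le\exp((\log n)^{o(1)})$.

## 5. Proofs

### 5.1. Proof of Theorem 1

We first treat one scale. We then combine the scales according to local volume growth, following the measured descent method of [15]; see also [2, 8].

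We may assume that $n$ is large. Take $N=\lceil C\log n\rceil$, with $C$ large enough for the Johnson–Lindenstrauss lemma on $n^6+1$ points and for $N\ge6\log_2n$. Take $m=\lceil C_0\log N\rceil$, enlarging $C_0$ so that $2^m\ge2N^{84}$. Let $X$ be $(6m+2)$-Euclidean.

**One scale.** Let $r>0$, and let a nonempty set $Z\subset X$ be coloured with $2\le q\le n^2$ colours. We claim that there is a map $\Phi:X\to\mathbb R^N$ with $|\Phi|\le1$ and Lipschitz constant at most $C\sqrt{\log q}/r$ such that
$$|\Phi(x)-\Phi(y)|\ge1/12\tag{5.1}$$
whenever $x$ and $y$ lie within distance $r$ of $Z$, and $Z\cap B(x,3r)$ and $Z\cap B(y,3r)$ share no colour.

Use Proposition 2 with $\delta=rN^{-42}$, so that $\Lambda=r/N$. The space $V=X_{r,\eta}$ has at most $n^6$ points. Give each of them the colour of a nearest point of $Z$. For $x,y$ as above, the balls of radius $r$ about them in $V$ share no colour.

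Apply Proposition 3 with $N^{84}\le T<2N^{84}$. Reduce the image, together with the origin, to dimension $N$, and multiply by $a=r/(C\sqrt{\log q})$. For large $C$ we obtain a map $F$ that satisfies (3.1), has $|F|\le2a$, and separates the required pairs by $a/2$. We also have $3a\le r$ and, as $n$ is large, $3\Lambda\le a/8$.

The map $u$ of Proposition 2 then has $|u|\le3a\le r$, so it is 3-Lipschitz on all pairs. It separates the required pairs by $a/4$. Thus $\Phi=u/(3a)$ proves the claim.

**All scales.** For $j\in\mathbb Z$, $r=2^j$ and $i\ge1$, define
$$h_j(x)=\log_2\frac{|B(x,45r)|}{|B(x,r/8)|},\qquad Y_{j,i}=\{x:2^{i-1}\le h_j(x)<2^i\}.$$
Suppose $Y=Y_{j,i}$ is nonempty. Let $Z$ be a maximal subset of $Y$ with mutual distances greater than $r/2$.

Fix $z\in Z$. The balls $B(z',r/8)$ with $z'\in Z\cap B(z,22r)$ are disjoint, and each satisfies
$$B(z',r/8)\subset B(z,23r)\subset B(z',45r).$$
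Hence there are fewer than $q=2^{2^i}\le n^2$ of them. We can therefore colour $Z$ with $q$ colours so that distinct points within distance $22r$ have different colours.

Let $\Phi$ be the corresponding map, and put
$$\phi=(1-16\,d(\cdot,Y)/r)_+,\qquad f_{j,i}=r\,(\phi,\phi\Phi).$$
The map $f_{j,i}$ is $C2^{i/2}$-Lipschitz. Let $f$ be the orthogonal sum of all the $f_{j,i}$.

Suppose $8r<d(x,y)\le16r$, and assume by symmetry that $|B(x,r/8)|\le|B(y,r/8)|$. Then $h_j(x)\ge1$, so $x\in Y_{j,i}$ for some $i$, and $\phi(x)=1$. Either $\phi(y)\le23/24$, or (5.1) applies and $|\Phi(x)-\phi(y)\Phi(y)|\ge1/24$. In both cases $|f(x)-f(y)|\ge r/24\ge c\,d(x,y)$.

For the upper bound, put
$$g_j(x)=\log_2\frac{|B(x,64r)|}{|B(x,r/16)|}.$$
If $f_{j,i}(x)\ne0$, then $x$ is within $r/16$ of $Y_{j,i}$, and so $g_j(x)\ge2^{i-1}$. Summing first over $i$ and then telescoping in $j$ gives
$$|f(x)-f(y)|^2\le C\,d(x,y)^2\sum_j\big(g_j(x)+g_j(y)\big)\le C\log n\;d(x,y)^2.\qquad\square$$

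### 5.2. Proof of Lemma 1

Take $m$ independent copies of the triple. Embed these $3m$ points together with $o$, placing $o$ at the origin, and call the resulting vectors $v_i$. Then
$$0\le\Big|\sum_iv_i\Big|^2=3m\sum_i|v_i|^2-\frac12\sum_{i\ne j}|v_i-v_j|^2.$$
There are $6m$ ordered pairs within triples and $9m(m-1)$ between triples. Take expectations and divide by $9m^2$. $\square$

### 5.3. Proof of Proposition 1

We coarsen the network by a random sequence of two operations. The argument rests on Lemmas 2 and 3, which are proved after the main proof with the help of Lemmas 4 and 5.

Put $L=\log N$ and $\varepsilon=N^{-40}$. To a network we attach the quantities
$$\mathcal M=\pi(V),\qquad\mathcal E=\int|\xi|^2d\mu,\qquad\mathcal W=\int(1+|\xi|^4)\,d\mu,$$
$$\mathcal S=\sum_x\pi(x)H(\Sigma_x),\qquad\mathcal K=\sum_x\pi(x)\kappa_x,\qquad\mathcal D=\int\|\Sigma_x^{1/2}-\Sigma_y^{1/2}\|_2^2\,d\mu.$$

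**The independent operation** ($\lambda=2$). Choose $o$ according to $\pi$, and two independent steps $(y_1,\xi_1)$, $(y_2,\xi_2)$ from $o$. The new network is the distribution of $(y_1,y_2,(\xi_2-\xi_1)/\sqrt2)$. By reversibility, it is the two-step walk labelled by the normalized sum of the labels.

**The coupled operation** ($\lambda=3$). Choose $o$ according to $\pi$. Let $e=(y,\xi,\theta)$ denote a step from $o$ together with the optimally coupled Gaussian vector. Take jointly Gaussian standard vectors $\theta_1,\theta_2,\theta_3$ with pairwise cross-covariance $-I/2$. Given them, draw $e_1,e_2,e_3$ independently, with $e_i$ distributed as $e$ given $\theta=\theta_i$.

The operator $Kf(e_1)=\mathbb E[f(e_2)|e_1]$ is self-adjoint and has norm at most $1/2$ on mean-zero functions. Define
$$u=\tfrac32(I-K)^{-1}(\xi-b_o).$$
Let $\tilde\mu$ be the distribution of $(y_1,y_2,(u(e_2)-u(e_1))/\sqrt3)$. This is a network with marginal $\pi$. Finally, at each $x$ where $s_x=\operatorname{tr}\tilde\Sigma_x$ exceeds $N$, add an atom of mass $(s_x-1)\pi(x)$ at $(x,x,0)$.

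**Lemma 2.** *Assume $|b_x|\le\varepsilon$ and $\operatorname{tr}\Sigma_x\le2N$ for all $x$. Let primes refer to the result of one operation. Then $\pi'\ge\pi$, $\mathcal M'\le\mathcal M+\mathcal E'$, and*
$$\pi'(x)b'_x=\tfrac{\sqrt\lambda}{2}\,\pi(x)(b_x+\mathbb E_xb_y).\tag{5.2}$$

*(a) For the independent operation,*
$$\mathcal E'\le\mathcal E+N^{-9}\mathcal W,\qquad\mathcal W'\le0.8\,\mathcal W+CN^2\mathcal M,$$
$$G:=\mathcal S'-\mathcal S+N^{-9}\mathcal W\ge\mathcal D/4.$$

*(b) For the coupled operation, $\operatorname{tr}\Sigma_x'\le N$, and for a suitable absolute constant $C_1$,*
$$\mathcal E'\le\mathcal E+C\mathcal K+N^{-9}\mathcal W,\qquad\mathcal W'\le C\mathcal W,$$
$$G:=\mathcal S'-\mathcal S+C_1L\mathcal K+N^{-9}\mathcal W\ge0,\qquad L\mathcal K'\le CL(\mathcal K+\mathcal D)+G.$$

**Lemma 3.** *Let $\mu_0,\dots,\mu_R$, with $R\le N$, be obtained by successive independent operations. Suppose that $\mu_0$ satisfies $\operatorname{tr}\Sigma_x\le N$ and $2^{R/2}|b_x|\le\varepsilon$ for all $x$. Then every $\mu_r$ satisfies $\operatorname{tr}\Sigma_x\le2N$, and*
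$$\sum_{r=0}^R\mathcal K_r\le C\big(L\mathcal K_0+\mathcal S_R-\mathcal S_0+N^{-9}\mathcal W_0\big).$$

**Proof of the proposition.** Start from $\mu_0=\mu$ and $\tau_0=1$. At each step, independently of the past, apply the coupled operation with probability $1/m$ and the independent operation otherwise. Multiply $\tau$ by the corresponding $\lambda$. Stop at the first index $I$ with $3\beta^2\tau_I\ge\varepsilon^2$. Since $\beta\ge2^{-N/2}$, we have $I\le N$.

By (5.2), the drift of $\mu_i$ is at most $\beta\sqrt{\tau_i}\le\varepsilon$. Hence, by induction, Lemmas 2 and 3 apply throughout. For the rest of this proof, $\mathbb E$ refers to the choice of operations. There are finitely many possible sequences, so all expectations below are finite.

*Energy.* Put
$$\bar E=\max_i\mathbb E\mathcal E_{i\wedge I},\qquad \bar W=\mathbb E\sum_{i\le I}\mathcal W_i,\qquad\bar K=\mathbb E\sum_{i<I}(\mathcal K_i+\mathcal D_i),\qquad\bar G=\mathbb E\sum_{i<I}G_i.$$
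Initially $\mathcal E_0,\mathcal K_0\le1$, $\mathcal W_0\le2$ and $\mathcal S_0\ge0$. Lemma 2 gives $\mathbb E\mathcal M_{i\wedge I}\le1+N\bar E$. For large $m$, the conditional mean of $\mathcal W_{i+1}$ is at most $0.9\,\mathcal W_i+CN^2\mathcal M_i$. Consequently,
$$\bar W\le CN^4(1+\bar E),\qquad\bar E\le1+C\bar K/m+N^{-9}\bar W.\tag{5.3}$$

The inequality $-a\log a\le12La+N^{-12}$ gives $\mathcal S\le12L\mathcal E+N^{-11}\mathcal M$. Telescoping the definitions of the $G_i$, we obtain
$$\bar G\le C\big(L\bar E+L\bar K/m+N^{-9}\bar W\big).\tag{5.4}$$

Split the sequence of networks into maximal runs joined by independent operations, and apply Lemma 3 to each run. The entropy increase along a run is at most the sum of its $G_i$. Every run but the first begins just after a coupled operation, so Lemma 2(b) bounds its initial term $L\mathcal K$. Therefore
$$\sum_{i\le I}\mathcal K_i\le C\Big(L+L\sum_{i\text{ coupled}}(\mathcal K_i+\mathcal D_i)+\sum_{i<I}G_i+N^{-9}\sum_{i\le I}\mathcal W_i\Big).$$
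All the $G_i$ are nonnegative, so Lemma 2(a) also gives $\mathbb E\sum_{i<I}\mathcal D_i\le8\bar G$. Taking expectations and using (5.4) yields
$$\bar K\le C\big(L+L\bar E+L\bar K/m+N^{-9}\bar W\big).$$

Now $L/m\le1/C_0$. For large $C_0$ we may absorb the term in $\bar K$, and (5.3) gives $\bar K\le CL(1+\bar E)$. Substituting this in (5.3) and enlarging $C_0$ again, we conclude that
$$\bar E\le2,\qquad\mathbb E\mathcal M_{i\wedge I}\le3N.\tag{5.5}$$

*Metric cost.* Put $\mathcal C_i=\tau_i^{-1}\int d(x,y)^2d\mu_i$. The added atoms contribute nothing. Integrating Lemma 1 over $o$ shows that $\mathcal C_{i\wedge I}$ is a supermartingale, so
$$\mathbb E\,\mathcal C_{i\wedge I}\le\mathcal C_0.\tag{5.6}$$

*Pairing.* By symmetry of the network,
$$\mathcal P_i:=\tau_i^{-1/2}\int\langle\xi,F(y)-F(x)\rangle\,d\mu_i=-2\tau_i^{-1/2}\int\langle b_x,F(x)\rangle\,d\mu_i.$$
Equations (5.2) and (3.1) give
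$$\mathcal P_i-\mathcal P_{i+1}=\tau_i^{-1/2}\int\langle b_x,F(y)-F(x)\rangle\,d\mu_i\le\varepsilon\sqrt{\mathcal C_i\mathcal M_i}+\beta\delta\mathcal M_i.$$
At the final time, the Cauchy–Schwarz inequality and the stopping rule give
$$\mathcal P_I\le\sqrt{\mathcal E_I\mathcal C_I}+\frac{\sqrt3\,\beta\delta}{\varepsilon}\sqrt{\mathcal E_I\mathcal M_I}.$$
Sum these bounds, take expectations, and use (5.5) and (5.6). For large $N$ we get
$$\mathcal P_0\le\big(\sqrt2+\sqrt3N^{3/2}\varepsilon\big)\sqrt{\mathcal C_0}+\big(\sqrt{18N}\,N^{40}+3N^2\big)\beta\delta\le2\sqrt{\mathcal C_0}+N^{41}\beta\delta.\qquad\square$$

We next show that a small perturbation cannot destroy much entropy.

**Lemma 4.** *Let $\Sigma\succeq0$ have trace at most $2N$. Let $U\succeq0$ be random, with*
$$\mathbb E\|U^{1/2}-\Sigma^{1/2}\|_2^2\le t,\qquad\|\mathbb EU-\Sigma\|_1\le t.$$
*Then, for large $N$,*
$$\mathbb EH(U)\ge H(\Sigma)-CLt-N^{-10}(1+\mathbb E\operatorname{tr}U^2).$$

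*Proof.* Put $\sigma=N^{-12}$ and $B=\Sigma+\sigma I$. For $a\ge0$ and $b\ge\sigma$,
$$a\log(a/b)-a+b\le CL(\sqrt a-\sqrt b)^2+\sigma a^2.$$
Indeed, if $a\le4b$, the left side is at most $(a-b)^2/b\le9(\sqrt a-\sqrt b)^2$. If $a>4b$, it is at most $\sigma a^2+2a\log(1/\sigma)$, and $a\le4(\sqrt a-\sqrt b)^2$.

Klein's principle and (2.1) now give
$$\mathbb E\operatorname{Ent}(U|B)\le CL(t+N\sigma)+\sigma\,\mathbb E\operatorname{tr}U^2.$$
To finish, use the identity
$$H(U)-H(B)=-\operatorname{Ent}(U|B)-\operatorname{tr}\big[(U-B)(I+\log B)\big],$$
together with $\|I+\log B\|_\infty\le CL$ and $H(B)\ge H(\Sigma)-CLN\sigma$. $\square$

**Proof of Lemma 2.** The assertions about $\pi'$ and $\mathcal M'$ follow from the definitions.

(a) Seen from $x$, the new label is $(\xi_1+\xi_2)/\sqrt2$ for two consecutive steps. This gives (5.2). It also shows that $\Sigma_x'$ differs from $\frac12(\Sigma_x+\mathbb E_x\Sigma_y)$ by at most $C\varepsilon\sqrt N$ in trace norm. The bound on $\mathcal E'$ follows, and the bound on $G$ follows from (2.3) and (2.4). For $\mathcal W'$, use
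$$|\xi_1+\xi_2|^4\le|\xi_1|^4+4|\xi_1|^2\langle\xi_1,\xi_2\rangle+10|\xi_1|^2|\xi_2|^2+2|\xi_2|^4$$
and condition on the first step.

(b) Fix $o$. Since $K\theta=-\theta/2$, we have
$$u=\Gamma_o\theta+v,\qquad v=\tfrac32(I-K)^{-1}(w-b_o).$$
Here $\mathbb E|v|^2\le9\kappa_o$, and $\mathbb Ev\theta^\top=0$ because $K$ is self-adjoint. Hypercontractivity, applied to the Neumann series for $u$, gives $\mathbb E|u|^4\le C\,\mathbb E_o|\xi|^4$. This proves $\mathcal W'\le C\mathcal W$.

Write $\theta_2=-\frac12\theta_1+\frac{\sqrt3}2\theta'$. Then $\theta'$ is standard Gaussian and independent of $\mathcal F=\sigma(o,e_1)$. Put
$$z=\tfrac2{\sqrt3}\big(v(e_2)-Kv(e_1)\big).$$
We have $\mathbb E[z|\mathcal F]=0$ and $\mathbb E[|z|^2\,|\,o]\le12\kappa_o$. Since $\mathbb E[\theta'|o,e_2]=\frac{\sqrt3}2\theta_2$, we also have $\mathbb E[z\theta'^\top|\,o]=0$.

Now view the new edge from $x=y_1$. The reversed first step $(x,o,\xi)$, where $\xi=-\xi(e_1)$, has distribution $\mu$. By the definition of $u$, we have $Ku(e_1)-u(e_1)=\frac32(\xi+b_o)$. The new label is therefore
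$$\tilde\xi=\tfrac{\sqrt3}2(\xi+b_o)+\tfrac12(\Gamma_o\theta'+z),\tag{5.7}$$
and its second term has conditional mean zero given $\mathcal F$. This proves (5.2).

Let $U$ be the conditional covariance of $\Gamma_o\theta'+z$ given $\mathcal F$. Then $\mathbb E[U|o]=\Gamma_o^2+\mathbb E[zz^\top|o]$. Hence (2.2) and (2.5) give
$$\|\mathbb E[U|o]-\Sigma_o\|_1\le13\kappa_o,\qquad\mathbb E\big[\|U^{1/2}-\Sigma_o^{1/2}\|_2^2\,\big|\,o\big]\le50\kappa_o.$$
Also $\mathbb E[\operatorname{tr}U^2|o]\le C\,\mathbb E_o|\xi|^4$. By (5.7),
$$\tilde\Sigma_x=\tfrac34\mathbb E_x(\xi+b_o)(\xi+b_o)^\top+\tfrac14\mathbb E_xU.$$
Taking traces gives the bound on $\mathcal E'$. Concavity of $H$, (2.4), and Lemma 4 applied conditionally on $o$ give
$$\tilde{\mathcal S}\ge\mathcal S-C_1L\mathcal K-N^{-9}\mathcal W.\tag{5.8}$$

Next, write $\xi=\Gamma_x\theta_x+w_x$ using the optimal coupling at $x$, with $\theta_x$ drawn from its conditional law given the first step. Given $x$, the vector $\theta''=\frac{\sqrt3}2\theta_x+\frac12\theta'$ is standard Gaussian, and
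$$\tilde\xi-\Gamma_x\theta''=\tfrac{\sqrt3}2(w_x+b_o)+\tfrac12(\Gamma_o-\Gamma_x)\theta'+\tfrac12z.$$
By (2.5), $\tilde{\mathcal K}\le C(\mathcal K+\mathcal D)$.

Finally, consider the atom added at a vertex $x$. It makes the trace equal to one. It raises $\mathcal S$ by $\pi(x)s_x\log s_x\ge L\pi(x)s_x$, and afterwards $x$ contributes at most $\pi(x)s_x$ to $\mathcal K'$. Thus
$$\mathcal S'\ge\tilde{\mathcal S},\qquad L\mathcal K'\le L\tilde{\mathcal K}+\mathcal S'-\tilde{\mathcal S}.$$
By (5.8), $G\ge\mathcal S'-\tilde{\mathcal S}$, which completes the proof. $\square$

The next lemma says that a Gaussian vector absorbs a martingale whose quadratic variation is nearly deterministic. Martingale embeddings of this kind are used for the central limit theorem in [12]. The stopping by projections is modelled on Cuculescu's construction [10].

**Lemma 5.** *Let $M_t=\int_0^tJ_s\,dB_s$, $0\le t\le1$, be a square-integrable Brownian martingale in $\mathbb R^N$, and put $Q=\int_0^1J_sJ_s^\top ds$. Let $A\succeq0$ be deterministic, let $\theta$ be independent of $B$, and let $j\ge4$. Then*
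$$W_2\big(M_1+\sqrt j\,A\theta,\ \sqrt{j+1}\,A\theta\big)^2\le C\,\mathbb E\|Q^{1/2}-A\|_2^2.$$

*Proof.* By continuity we may take $A$ invertible. Put $\Delta=\|Q^{1/2}-A\|_2$.

Define $\hat M_t=\int_0^tR_sJ_s\,dB_s$, with quadratic variation matrix $\hat Q_t$, where $R_s$ is the orthogonal projection onto the range of $4A^2-\hat Q_s$. More precisely, start with $R=I$, keep it fixed until the rank of $4A^2-\hat Q_s$ drops, and then update it. There are at most $N$ updates, the projections decrease, and $\hat Q:=\hat Q_1\preceq4A^2$.

Let $P=I-R_1$. Then $I-R_s\preceq P$, $R_sPR_s\preceq P$, and $P(4A^2-\hat Q)=0$. Hence
$$4\|PA\|_2^2=\operatorname{tr}P\hat Q\le\operatorname{tr}PQ\le(\|PA\|_2+\Delta)^2.$$
It follows that $\|PA\|_2\le\Delta$, and so, pathwise,
$$\int_0^1\|(I-R_s)J_s\|_2^2\,ds\le\operatorname{tr}PQ\le4\Delta^2.$$
Thus $\mathbb E|M_1-\hat M_1|^2\le4\,\mathbb E\Delta^2$. By (2.2), we also have $\|\hat Q^{1/2}-A\|_2\le4\Delta$.

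Put $Y=(j+1)A^2-\hat Q\succeq A^2$. The martingale $\exp\big(i\langle v,\hat M_t\rangle+\frac12v^\top\hat Q_tv\big)$ is bounded for each $v$. Its mean is one, so $\hat M_1+Y^{1/2}\theta$ has exactly the law of $\sqrt{j+1}\,A\theta$. It remains to compare $Y^{1/2}$ with $\sqrt j\,A$.

For $S\succeq0$ and $T\succ0$, let $\mathcal L_{S,T}$ be the positive operator $Z\mapsto SZ+ZT$ on matrices. Computing in eigenbases of $S$ and $T$ gives
$$\|S^{1/2}-T^{1/2}\|_2^2\le\langle S-T,\mathcal L_{S,T}^{-1}(S-T)\rangle\le2\|S^{1/2}-T^{1/2}\|_2^2.$$
We have $Y-jA^2=A^2-\hat Q$ and $\mathcal L_{Y,jA^2}\succeq\frac14\mathcal L_{\hat Q,A^2}$. Therefore
$$\|Y^{1/2}-\sqrt j\,A\|_2^2\le8\|\hat Q^{1/2}-A\|_2^2\le C\Delta^2.\qquad\square$$

**Proof of Lemma 3.** The network $\mu_r$ consists of $2^r$ steps of the walk of $\mu_0$, labelled by the normalized sum of the labels. Subtract from each label its conditional mean, and call the resulting normalized sum $M^{(r)}$. It differs from the label of $\mu_r$ by at most $\varepsilon$, and $\mathbb E_x|M^{(r)}|^2\le N$. This proves the trace bound.

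Let $\rho_r$ be defined like $\mathcal K_r$, with $M^{(r)}$ in place of the label. Then
$$\rho_0\le\mathcal K_0,\qquad\mathcal K_r\le2\rho_r+2\varepsilon^2\mathcal M_0.\tag{5.9}$$

*Embedding the steps.* Realize a step $(y,\xi,\theta)$ from $x$ as a function of an $(N+1)$-dimensional Brownian motion on $[0,1]$, with $\theta$ the endpoint of its first $N$ coordinates. The Doob martingale of $\xi-b_x$ has integrand $(\Gamma_x,0)$ plus the integrand of $w-b_x$. By (2.2) and (2.5), its quadratic variation matrix $Q$ satisfies
$$\mathbb E_x\|Q^{1/2}-\Sigma_x^{1/2}\|_2^2\le6\kappa_x,\qquad\|\mathbb E_xQ-\Sigma_x\|_1=|b_x|^2\le\kappa_x.$$
The Burkholder–Davis–Gundy inequality gives $\mathbb E_x\operatorname{tr}Q^2\le C\,\mathbb E_x|\xi|^4$.

Use fresh Brownian motions for successive steps. Then $M^{(r)}$ is the endpoint of a Brownian martingale whose quadratic variation $Q^{(r)}$ is the average of those of its steps. Put $\mathcal H_r=\mathbb E_\pi H(Q^{(r)})$. This sequence is nondecreasing by concavity and stationarity.

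Lemma 4 bounds $\mathcal H_0$ from below. Concavity and (2.4) bound $\mathcal H_R$ from above. Together they give
$$\mathcal H_R-\mathcal H_0\le\mathcal S_R-\mathcal S_0+CL\mathcal K_0+\tfrac12N^{-9}\mathcal W_0.\tag{5.10}$$

*A contraction.* We claim that, for $s\ge1$ and $r+s\le R$,
$$\rho_{r+s}\le C2^{-s}\rho_r+C4^s(\mathcal H_{r+s}-\mathcal H_r).\tag{5.11}$$
Put $t=2^s$ and $\Delta=\mathcal H_{r+s}-\mathcal H_r$. Consider $t$ consecutive blocks of $2^r$ steps. Let $Z_0,\dots,Z_t$ be their endpoints, $M_1,\dots,M_t$ their normalized martingale sums, and $Q_1,\dots,Q_t$ the quadratic variations. Applying (2.3) pathwise gives
$$\mathbb E_\pi\|Q_i^{1/2}-Q_j^{1/2}\|_2^2\le2t\Delta.$$

Set $A_x=\mathbb E_xQ_1^{1/2}$ and $A=A_{Z_0}$. The matrix $A_{Z_1}$ is the best mean-square predictor of $Q_2^{1/2}$ from the first block. By stationarity,
$$\mathbb E_\pi\|Q_1^{1/2}-A\|_2^2=\mathbb E_\pi\|Q_2^{1/2}-A_{Z_1}\|_2^2\le\mathbb E_\pi\|Q_2^{1/2}-Q_1^{1/2}\|_2^2\le2t\Delta.$$
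The triangle inequality and conditional Jensen then give, for every $i$,
$$\mathbb E_\pi\|A_{Z_{i-1}}-A\|_2^2\le\mathbb E_\pi\|Q_i^{1/2}-A\|_2^2\le8t\Delta.\tag{5.12}$$

The second moment matrix of a block started at $x$ is $\mathbb E_xQ_1\succeq A_x^2$. By (2.1),
$$\|(\mathbb E_xQ_1)^{1/2}-A_x\|_2^2\le\mathbb E_x\|Q_1^{1/2}-A_x\|_2^2.$$
Combine this with (5.12), and with (2.5) for the law of a block. Conditionally on the earlier blocks, $M_i$ can then be coupled with $A\theta$, and the squared error has $\mathbb E_\pi$-integral at most $C(\rho_r+t\Delta)$.

For an independent $\theta$, put
$$S_i=M_1+\dots+M_i+\sqrt{t-i}\,A\theta.$$
We compare the laws of $S_i$ and $S_{i-1}$ given $Z_0$ by conditioning on the first $i-1$ blocks.

- For the at most four indices with $t-i<4$, the preceding coupling bounds the integrated squared distance by $C(\rho_r+t\Delta)$.
- For all other indices, Lemma 5 and (5.12) bound it by $Ct\Delta$.

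Given $Z_0$, the vector $S_0$ is Gaussian, and $S_t=\sqrt t\,M^{(r+s)}$. The triangle inequality for $W_2$ and Minkowski's inequality give
$$\sqrt{t\rho_{r+s}}\le C\sqrt{\rho_r}+Ct\sqrt{t\Delta}.$$
This proves (5.11).

*Summation.* Fix an absolute constant $s_0$ for which the first coefficient in (5.11) is at most $1/2$. For $1\le r<s_0$, bound $\rho_r$ by (5.11) starting from level $0$. For $r\ge s_0$, start from level $r-s_0$. Summing and absorbing gives
$$\sum_{r\le R}\rho_r\le C(\rho_0+\mathcal H_R-\mathcal H_0).$$
The lemma now follows from (5.9) and (5.10). $\square$

### 5.4. Proof of Proposition 2

Let $J:X\times X\to\mathbb R^N$ be antisymmetric and supported on pairs with $0<d(x,y)\le2r$. Put $\operatorname{div}J(x)=\sum_yJ(x,y)$. By finite-dimensional duality, it suffices to prove that every such $J$ satisfies
$$\sum_{x,y}\langle J(x,y),F(y)-F(x)\rangle\le3\sum_{x,y}|J(x,y)|\,d(x,y)+6\Lambda\sum_x|\operatorname{div}J(x)|.\tag{5.13}$$
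Indeed, the left side equals $-2\sum_x\langle\operatorname{div}J(x),F(x)\rangle$. After minimizing over $J$ with prescribed divergence, the right side is twice the support function of the set of maps $u+v$, where $u$ is 3-Lipschitz on the given pairs and $|v|\le3\Lambda$.

Cancel directed cycles separately in each coordinate of $J$. This preserves the divergence and does not increase any $|J(x,y)|$. Each coordinate then decomposes into paths, so we may assume that
$$|J(x,y)|\le\sqrt N\sum_z|\operatorname{div}J(z)|.$$

We build a network on $X_{r,\eta}$. For each ordered pair with $J(x,y)\ne0$, orient the pieces of its segment from $x$ to $y$. Give each piece mass $\eta|J(x,y)|$ and label $J(x,y)/|J(x,y)|$. At each $x\in X$, add an atom at $(x,x,0)$ of mass $\Lambda|\operatorname{div}J(x)|$.

The drift vanishes at the subdivision points. On $X$ it is at most $\beta=\eta/\Lambda=n^{-3}$, which lies in the range allowed by Proposition 1. Every piece has length at most $\eta$. Since $n^2\sqrt N\eta\le\Lambda$, the total mass satisfies
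$$\mathcal M\le\sum_{x,y}|J(x,y)|\,d(x,y)+2\Lambda\sum_x|\operatorname{div}J(x)|.$$

Apply Proposition 1 to the network divided by $\mathcal M$. The increments of $F$ telescope along each segment, and we obtain
$$\eta\sum_{x,y}\langle J(x,y),F(y)-F(x)\rangle\le(2\eta+\beta\Lambda)\mathcal M=3\eta\mathcal M.$$
This is (5.13). $\square$

### 5.5. Proof of Proposition 3

The reduction to reversible chains is in the spirit of Ball [4]. Bounding the variation of heat kernels by entropy increments goes back to [13, 5].

Put $h=\log q$ and $\omega(x,y)=C_2h\,(d(x,y)^2/r^2+1/T)$, where $C_2$ is a large constant. Call a pair *separated* if its two balls of radius $r$ share no colour.

The matrices $(|\Psi(x)-\Psi(y)|^2)$ with $|\Psi|\le1$ form a compact convex set. Suppose that no map with $|\Psi(x)-\Psi(y)|^2\le\omega(x,y)$ has the required separation. Then there are symmetric nonnegative weights $a,b$ on pairs of distinct points, with $b$ supported on separated pairs, such that every $\Psi$ with $|\Psi|\le1$ satisfies
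$$\sum a_{xy}\big(|\Psi(x)-\Psi(y)|^2-\omega(x,y)\big)+\sum b_{xy}\big(\tfrac14-|\Psi(x)-\Psi(y)|^2\big)>0.\tag{5.14}$$
Taking $\Psi$ constant shows that we may normalize $\sum b_{xy}=1$, and that then $\sum a_{xy}\omega(x,y)<1/4$.

Set $w=24ha/T$. Then
$$\sum w_{xy}\le1,\qquad\sum w_{xy}d(x,y)^2\le\frac{6r^2}{C_2T}.$$
Let $\pi(x)=\sum_y(2w_{xy}+b_{xy})$, which has total mass at most 3. Consider the reversible chain $Z_s$ that moves from $x$ to $y\ne x$ with probability $w_{xy}/\pi(x)$ and otherwise stays at $x$. It stays with probability at least $1/2$. Points with $\pi(x)=0$ are absorbing.

Lemma 1, with its second term dropped, and reversibility give
$$\mathbb E_\pi d(Z_0,Z_{2s})^2\le\frac{2m}{m-1}\,\mathbb E_\pi d(Z_0,Z_s)^2.$$
Iterate this at most $m$ times, and then use binary expansion and the triangle inequality. For all $s<T$ we obtain
$$\mathbb E_\pi d(Z_0,Z_s)^2\le25T\sum w_{xy}d(x,y)^2\le150\,r^2/C_2.\tag{5.15}$$

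Let $p_s(x)$ be the law of the colour of $Z_s$ started at $x$, and put $\Psi_s(x)=\sqrt{p_s(x)}\in\mathbb R^q$. The sum $\sum_x\pi(x)H(p_s(x))$ of Shannon entropies lies in $[0,3h]$. By (2.3) for diagonal matrices and the holding probability, its increase from time $s$ to time $s+1$ is at least
$$\mathbb E_\pi|\Psi_s(Z_1)-\Psi_{s+1}(Z_0)|^2\ge\tfrac12\sum w_{xy}|\Psi_s(x)-\Psi_s(y)|^2.$$
Hence some $s<T$ satisfies $\sum a_{xy}|\Psi_s(x)-\Psi_s(y)|^2\le1/4$.

Let $\ell_x$ be the probability that $Z_s$, started at $x$, lies outside $B(x,r)$. For a separated pair, the total variation distance between $p_s(x)$ and $p_s(y)$ is at least $1-\ell_x-\ell_y$. It is also at most $|\Psi_s(x)-\Psi_s(y)|$. By (5.15), for large $C_2$,
$$\sum b_{xy}|\Psi_s(x)-\Psi_s(y)|^2\ge1-4\sum_x\pi(x)\ell_x\ge3/4.$$
This contradicts (5.14). $\square$

### 5.6. Proof of Theorem 2

As in [9], we modify the metric of an expander that is locally a tree. The extra power of $\log n$ comes from the fact, studied by Doust and Weston [11], that finite trees have negative type with exponent greater than one. We prove the quantitative form that we need.

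**Trees.** Put $\alpha=1+1/(4k)$. We claim that any $k$ points of a metric tree $(\mathsf T,\rho)$ are Euclidean for the distance $\rho^{\alpha/2}$.

The subtree that they span splits, at the given points and the branch points, into at most $2k$ segments. On measures of total mass zero supported on the segment endpoints, consider the form
$$\mathcal Q(\nu,\nu')=-\tfrac12\sum_{x,y}\nu(x)\nu'(y)\rho(x,y)^\alpha.$$
These measures are spanned by the differences $\nu_e=\delta_x-\delta_y$, one for each segment $e=xy$, and $\mathcal Q(\nu_e,\nu_e)=|e|^\alpha$.

Two distinct segments lie on a common path. If they have lengths $s,t$ and are at distance $g$, then
$$|\mathcal Q(\nu_e,\nu_{e'})|=\frac{\alpha(\alpha-1)}2\int_0^s\!\!\int_0^t(g+u+v)^{\alpha-2}\,du\,dv\le2(\alpha-1)(st)^{\alpha/2}.$$
Here we used $(g+u+v)^{\alpha-2}\le(uv)^{\alpha/2-1}$. After normalizing the diagonal, the matrix of $\mathcal Q$ is diagonally dominant. Schoenberg's criterion proves the claim.

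**A cutoff.** On $\mathbb R^k$, let $\psi(z)=(1-2|z|)_+$, and define
$$\varphi(|z|)=\frac{\langle\psi,\psi(\cdot-z)\rangle}{\|\psi\|_{L_2}^2}.$$
This is a positive definite radial function that vanishes for $|z|\ge1$. For $t>0$,
$$0<1-\varphi(t)\le\frac{t^2\|\partial_1\psi\|_{L_2}^2}{2\|\psi\|_{L_2}^2}=\frac{(k+1)(k+2)}{k}\,t^2\le Ckt^2.$$

**The space.** By [17], for large $n$ there is a 6-regular graph with at most $n$ vertices, girth $g\ge c\log n$, and second adjacency eigenvalue at most $2\sqrt5$. Let $\rho$ be its graph metric. Put $R=g/(8k)$ and
$$d(x,y)^2=1-\varphi\big((\rho(x,y)/R)^{\alpha/2}\big).$$

Given $k$ vertices, split them into the connected components of the relation $\rho<R$. Each component has diameter less than $g/8$, so $\rho$ is a tree metric on it. By the claim, the kernel $1-d^2$ is positive semidefinite on each component. It vanishes between components. Hence $d$ is a $k$-Euclidean metric.

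On edges we have $d^2\le CkR^{-\alpha}$. Since $R\le g/24$, the girth bound shows that at least half of all pairs have $\rho\ge R$, and these pairs have $d=1$. By the spectral gap, the mean of $|f(x)-f(y)|^2$ over all pairs is at most $C$ times its mean over edges, for every Hilbert-valued $f$. Therefore
$$c_2(X)^2\ge cR^\alpha/k\ge c\,(\log n)^\alpha/k^2.\qquad\square$$

## References

1. H. Araki and S. Yamagami. An inequality for Hilbert–Schmidt norm. *Comm. Math. Phys.* 81 (1981).
2. S. Arora, J. R. Lee and A. Naor. Euclidean distortion and the sparsest cut. *J. Amer. Math. Soc.* 21 (2008).
3. S. Arora, L. Lovász, I. Newman, Y. Rabani, Y. Rabinovich and S. Vempala. Local versus global properties of metric spaces. *SIAM J. Comput.* 41 (2012).
4. K. Ball. Markov chains, Riesz transforms and Lipschitz maps. *Geom. Funct. Anal.* 2 (1992).
5. I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. *Ann. Probab.* 43 (2015).
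6. J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. *Israel J. Math.* 52 (1985).
7. D. Chakarov, S. Mahabadi, Y. Makarychev and A. Vakilian. Bourgain's theorem for a union of Euclidean metric spaces. arXiv:2611.08546.
8. A. Chang, A. Naor and K. Ren. Random zero sets with local growth guarantees. arXiv:2410.21931.
9. M. Charikar, K. Makarychev and Y. Makarychev. Local global tradeoffs in metric embeddings. *SIAM J. Comput.* 39 (2010).
10. I. Cuculescu. Martingales on von Neumann algebras. *J. Multivariate Anal.* 1 (1971).
11. I. Doust and A. Weston. Enhanced negative type for finite metric trees. *J. Funct. Anal.* 254 (2008).
12. R. Eldan, D. Mikulincer and A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48 (2020).
13. A. Erschler and A. Karlsson. Homomorphisms to $\mathbb R$ constructed from random walks. *Ann. Inst. Fourier* 60 (2010).
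14. W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26 (1984).
15. R. Krauthgamer, J. R. Lee, M. Mendel and A. Naor. Measured descent: a new embedding method for finite metrics. *Geom. Funct. Anal.* 15 (2005).
16. N. Linial, E. London and Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. *Combinatorica* 15 (1995).
17. A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. *Combinatorica* 8 (1988).
18. E. Nelson. The free Markoff field. *J. Funct. Anal.* 12 (1973).
19. R. O'Donnell and T. Schramm. Sherali–Adams strikes back. arXiv:1812.09967.
20. R. T. Powers and E. Størmer. Free states of the canonical anticommutation relations. *Comm. Math. Phys.* 16 (1970).
21. I. J. Schoenberg. Metric spaces and positive definite functions. *Trans. Amer. Math. Soc.* 44 (1938).
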